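\documentclass[11pt,a4paper]{amsart}
\usepackage[a4paper,centering,left=3cm,right=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{thmi}{Theorem}
\newtheorem{coroi}[thmi]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\BA}{\mathbb{A}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BF}{\mathbb{F}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\Qb}{\overline{\BQ}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\nv}{\Vert v\Vert}
\newcommand{\ab}{\lvert\cdot\rvert}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
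\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\BCh}{BC}
\DeclareMathOperator{\IH}{IH}

\title[Eisenstein extensions at the bad primes]{Harder's Eisenstein extensions at the bad primes and the Bloch-Beilinson conjectures in analytic rank one}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2010]{Primary: 11G40, 14G35; Secondary: 11F75, 11F80, 14C25}
\keywords{Eisenstein cohomology, biextensions, height pairings, Taylor-Wiles primes.}

\begin{document}

\begin{abstract}
Let $\Pi$ be a conjugate-symplectic automorphic representation of $\GL_m$ over an imaginary quadratic field, coming from a definite unitary group and satisfying a gap condition at infinity. When $L(s,\Pi)$ vanishes at the centre, Harder's construction gives an extension of motives in the Eisenstein cohomology of a Shimura variety of signature $(m+1,1)$.

For a simple zero, we prove that its local heights vanish at all finite places. The conductor is arbitrary, and only places of split multiplicative type are excluded. The global height is then an explicit multiple of $L'(\frac12,\Pi)$, and the underlying algebraic cycle has infinite order.

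For Hecke characters and Picard surfaces no place is excluded. This carries out the program of Bajpai and Cavicchi at the level of Chow groups.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Gross-Zagier formula \cite{GZ} turns a simple central zero of the $L$-function of an elliptic curve over $\BQ$ into a point of infinite order. Bloch \cite{Blo} and Beilinson \cite{Bei} predict the same for every motive of weight $-1$, with a homologically trivial cycle in place of the point.

Harder \cite{Har93} proposed to find the corresponding extensions in the cohomology of non-compact Shimura varieties. A central zero removes a pole of an Eisenstein series, so that a class at the cusps extends to the whole variety. Bajpai and Cavicchi \cite{BC} carried out this construction for Hecke characters and Picard surfaces. They left open whether their extensions are non-trivial, and proposed to decide this by computing a height.

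That height is a sum of local terms. The term at infinity is read off from the constant term of the Eisenstein series. The terms at the bad primes are multiples of logarithms, and could a priori cancel it. They cannot be avoided, because the Hecke characters in question ramify wherever the quadratic field does. The main point of this article is that these terms are zero. The proof uses no integral model at a bad prime, and it works in every rank.

Let $F$ be an imaginary quadratic field, with quadratic character $\omega$. Let $H$ be the unitary group of a positive definite hermitian space of dimension $m\geq1$ over $F$. Let $\tau$ be an automorphic representation of $H(\BA)$ whose base change $\BCh(\tau)$ is an isobaric sum of unitary cuspidal representations. Let $\chi$ be a unitary Hecke character of $F$ with $\chi|_{\BA^\times}=\omega^m$, and put
\[
\Pi:=\BCh(\tau)\otimes\chi^{-1}.
\]
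The parameter of $\Pi_\infty$ is a sum of characters $(z/\bar z)^{h_i}$, with distinct $h_i\in\frac12+\BZ$. Write $\nv$ for the norm of a finite place $v$ of $F$. We assume throughout:
\begin{enumerate}
\item[(a)] no $h_i$ equals $\pm\frac12$;
\item[(b)] for each finite $v$, some lift $w$ of the geometric Frobenius does not have the eigenvalue $\nv^{1/2}$ in the Weil-Deligne representation of $\Pi_v$.
\end{enumerate}
Condition (a) is what makes Harder's Eisenstein series cohomological. Condition (b) excludes the analogue of split multiplicative reduction. It holds at $v$ whenever the monodromy operator of $\Pi_v$ has no Jordan block of even size, and hence always when $m=1$.

Put $n=m+1$. The pairs $(\chi,\tau)$ and $(\chi^{-1},\tau^\vee)$ give induced modules $I_f$ and $I'_f$ in the degree $n$ boundary cohomology of a Shimura variety of signature $(n,1)$. To a class $\Psi\in I_f$ we attach \emph{boundary cycles} on a smooth projective variety $Z$ over $F$ (Definition~\ref{cycle}). Here $Z$ is a compactified Kuga variety times a power of a CM elliptic curve. If $L(\frac12,\Pi)=0$, these cycles are homologically trivial, and their Abel-Jacobi class gives Harder's extension.

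\begin{thmi}\label{main}
Suppose that $L(s,\Pi)$ has a simple zero at $s=\frac12$. There are classes $\Psi\in I_f$ and $\Psi'\in I'_f$, with algebraic coefficients and disjoint supports, whose local heights $h_v(\Psi,\Psi')$ and boundary cycles have the following properties.
\begin{enumerate}
\item For infinitely many $\ell$, the $\ell$-adic local height $h_v(\Psi,\Psi')$ is zero at every finite place $v\nmid\ell$.
\item We have $h_\infty(\Psi,\Psi')\in\Qb^\times\cdot\pi^m\,L'(\tfrac12,\Pi)/L(\tfrac32,\Pi)$.
\item Every boundary cycle for $\Psi$ is homologically trivial and is non-zero in $\CH(Z)\otimes\Qb$.
\end{enumerate}
\end{thmi}

The case $m=1$ is that of \cite{BC}, written for the unitary group instead of the similitude group. In their normalization it reads as follows.

\begin{coroi}\label{hecke}
Let $k\geq0$. Let $\phi$ be a Hecke character of $F$ of type $(k,-k-3)$ or $(-k-3,k)$, of any conductor, with $\phi|_{\BA^\times}=\omega\ab_\BQ^3$. If $L(\phi,s)$ has a simple zero at $s=-1$, then one of Harder's extensions on the Picard surfaces of $F$ is induced by a cycle of infinite order. Its height $h$ against a second boundary cycle satisfies
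\[
L'(\phi,-1)\in\Qb^\times\cdot c^+\cdot h,
\]
where $c^+$ is Deligne's period for the central point.
\end{coroi}

\begin{coroi}\label{glm}
Let $\Pi$ be a conjugate-symplectic cuspidal representation of $\GL_m(\BA_F)$, with distinct exponents $h_i\in\frac12+\BZ$, satisfying \emph{(a)} and \emph{(b)}. Suppose that $m\not\equiv2\pmod4$, or that $\Pi$ is square-integrable at a finite non-split place. If $L(s,\Pi)$ has a simple zero at $s=\frac12$, then the conclusions of Theorem~\ref{main} hold for $\Pi$.
\end{coroi}

\subsection{Ideas of proof}
The height at $v$ is the monodromy of a biextension, from one set of cusps to another. We show that it is divisible by every power of $\ell$.

To do so we add level structure at a Taylor-Wiles prime $q\equiv1\pmod{\ell^r}$. A cyclic group $\Delta$ of order at least $\ell^r$ then acts freely on the cusps, so our boundary class becomes a norm from $\Delta$. Comparing Frobenius eigenvalues at $v$ shows that the monodromy is $\Delta$-invariant. It remains to prove that it is \emph{integral} at the new level.

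Integrality can fail for two reasons. The first is a congruence with a cusp form that has monodromy at $v$. We remove such forms with a Hecke operator at $v$, using that the Eisenstein series is non-tempered there. The second is torsion outside the middle degree. We remove it by a vanishing theorem modulo $\ell$, proved on the special fibre at $q$.

\subsection{What is not proved}
We prove non-triviality in the Chow group. We do not prove that the extension of Hodge structures, or of Galois representations, is non-split. That would follow from the conjectural injectivity of the Abel-Jacobi maps. Nor do we give an upper bound for the Chow group.

\subsection{Related work}
The extensions, and the expectation that their height is a central derivative, are due to Harder \cite{Har87,Har93}. For Siegel threefolds, the need for a rigorous version of his height computation is pointed out in \cite{C+}. The biextensions attached to a partition of the cusps are those of \cite{BC}. We use Scholl's description \cite{Sch94} of local heights through mixed motives. For modular curves, heights of cusps were related to constant terms by K\"uhn \cite{Kuh}. Selmer classes were obtained from the same non-tempered parameters by $p$-adic deformation in \cite{BeCh} and \cite{SU}; that method does not give cycles.

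For groups of rank two there are Gross-Zagier formulas in higher weight based on CM points. The most general one, due to Liu \cite{Liu}, allows CM base fields and any ramification. In higher rank, Li and Liu \cite{LL} deduce the non-vanishing of Chow groups from a simple zero. They require even rank, minimal weight, a base field that is not imaginary quadratic, and very mild ramification at the non-split places. Like them, we separate supports at two auxiliary primes.

The primes $q$ are modelled on those of \cite{TW}. The use of affine strata to bound torsion cohomology goes back to Boyer \cite{Boy} and Caraiani-Scholze \cite{CS}. Their vanishing theorems, and that of \cite{YZ}, concern generic Hecke eigensystems, whereas ours is generic at no split prime.

\subsection{Structure of the article}
Section~\ref{prel} lists the results we quote. Sections~\ref{bdry} and~\ref{eis} describe boundary and Eisenstein cohomology. Section~\ref{biext} defines the cycles and the local heights, and computes the height at infinity. Section~\ref{vanish} contains two vanishing results. They are applied to the finite places in Section~\ref{finite}, which ends with the proofs of the statements above.

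\section{Preliminaries}\label{prel}
This section introduces the Shimura varieties and records what we need about the automorphic and Galois representations in their cohomology.

\subsection{Basic notations and conventions}
We fix $F\subset\Qb\subset\BC$ and write $G_F$ for the absolute Galois group. A prime $\ell$ always comes with an embedding $\Qb\hookrightarrow\Qb_\ell$. Uniformizers correspond to geometric Frobenius elements, and algebraic Hecke characters are identified with their $\ell$-adic characters. We put $\xi^*(x)=\xi(\bar x)^{-1}$.

Let $W_0$ be the hermitian space defining $H$. Let $G$ be the unitary group of $Fe_+\oplus W_0\oplus Fe_-$, where $e_+,e_-$ is a hyperbolic pair. The stabilizer of $Fe_+$ is a parabolic subgroup $P=MU$, with $M(\BQ)=F^\times\times H(\BQ)$. We write $\Ind$ for normalized induction from $P$.

\subsection{Shimura varieties and local systems}
The symmetric space $\mathcal D$ consists of the lines spanned by the vectors $ze_++u+e_-$ with
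\[
y:=-2\,\mathrm{Re}\,z-|u|^2>0.
\]
Levels $K=\prod K_p$ are always neat. The Shimura variety $S_K$ has dimension $n$ over $F$. Its Baily-Borel compactification $S_K^*$ adds finitely many cusps.

Over a finite extension of $F$, the variety $S_K$ is open and closed in a PEL Shimura variety for $G\times\mathrm{Res}_{F/\BQ}\mathbb G_m$ \cite{RSZ}. There it carries an abelian scheme $A$ and a CM elliptic curve $E$. An irreducible representation $V$ of $G_{\Qb}$ defines a variation of Hodge structure and $\ell$-adic sheaves, of weight $0$. They are cut out by algebraic correspondences from a Tate twist of the relative cohomology of a fibre power $Y$ of $A\times E$. We regard $Y$ as a variety over $F$.

The intersection cohomology $\IH^i$ of $S_K^*$ equals $H^i(S_K,V)$ for $i<n$, interior cohomology $H^n_!$ for $i=n$, and $H^i_c(S_K,V)$ for $i>n$. It is pure of weight $i$ and is computed by the discrete spectrum \cite{Zuc}. An \emph{eigensystem} $\mu$ is a character of the spherical Hecke algebra at almost all split primes. We denote generalized eigenspaces by $[\mu]$.

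\subsection{Automorphic and Galois representations}

\begin{thm}\label{class}
Let $\pi$ be a cohomological discrete automorphic representation of $G$ or $H$.
\begin{enumerate}
\item It has a base change $\BCh(\pi)$ with Arthur parameter $\boxplus_i\Pi_i[d_i]$, compatible with $\pi$ at almost all primes and at all split primes. The $\Pi_i$ are cuspidal and everywhere tempered.
\item There is a semisimple representation $\rho_\pi$ of $G_F$, de Rham with distinct Hodge-Tate weights. Up to semisimplification, it corresponds to $\BCh(\pi)_v\otimes|\det|^{-n/2}$ at every $v\nmid\ell$.
\item Suppose that all $d_i$ equal $1$. Then $\pi_p$ is tempered, with $L$-parameter given by $\BCh(\pi)$, for all $p$. For $G$ and $v\mid p$, a character of $F_v^\times\subset M(\BQ_p)$ occurring in a normalized Jacquet module of $\pi_p$ is a constituent of the semisimplified parameter of $\BCh(\pi)_v$.
\end{enumerate}
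\end{thm}

See \cite{Shi,Car} for (1) and (2). Part (3) is the endoscopic classification \cite{Mok,CZ}, with its compatibility with parabolic induction \cite{DHKM}. The last inputs to that classification are supplied by \cite{AG+,HD}. For $m=1$, the results of \cite{Rog} suffice.

We will use that the eigenvalues of a Frobenius lift in a tempered parameter form \emph{strings}
\begin{equation}\label{string}
\zeta\nv^{(1-d)/2},\ \zeta\nv^{(3-d)/2},\ \dots,\ \zeta\nv^{(d-1)/2},\qquad|\zeta|=1.
\end{equation}

We normalize canonical models so that the congruence relation \cite{Wed} takes the following form. At almost all places of degree one, Frobenius on $\IH^i[\mu]$ is killed by its characteristic polynomial in $\rho_\mu$. The opposite convention only exchanges $v$ and $\bar v$.

\begin{lemma}\label{ES}
Every eigenvalue of $\gamma\in G_F$ on $\IH^i[\mu]$ is an eigenvalue of $\gamma$ on the weight $i$ summand of $\rho_\mu$.
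\end{lemma}
\begin{proof}
For Frobenius elements this follows from the congruence relation and purity. The condition is closed, so Chebotarev's theorem gives the rest.
\end{proof}

\section{Boundary cohomology}\label{bdry}
We recall the structure of boundary cohomology and introduce cohomology with compact support towards a part of the cusps.

\subsection{Automorphic, Galois and Hodge structure}
Let $\CO$ be the ring of integers of a large finite extension of $\BQ_\ell$. Let $V_\CO$ be a $K_\ell$-stable lattice and $\bar V$ its reduction.

\begin{prop}\label{boundary}
In the limit over $K$, boundary cohomology $\partial H^i(V)$ is a direct sum of modules $\Ind(\xi\otimes\tau')_f$, where $\xi\otimes\tau'$ is automorphic on $M$.
\begin{enumerate}
\item We have $|\xi|=\ab^s$, with $s<0$ if $i<n$ and $s>0$ if $i\geq n$.
\item The group $G_F$ acts on this summand by the algebraic Hecke character $\xi^*\ab^{-n/2}$. The same character gives its Hodge structure.
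\item For $q\neq\ell$, left translation by $\BZ_q^\times\subset M(\BA_f)$ preserves the image of $\partial H^i(V_\CO)$.
\end{enumerate}
\end{prop}
\begin{proof}
The cusp represented by $g\in G(\BA_f)$ contributes the cohomology of the nilpotent group $U(\BQ)\cap gKg^{-1}$, which is $H^i(\mathrm{Lie}\,U,V)$. Kostant's theorem gives the decomposition and (1), as in \cite{Har87}. Part (2) is the main theorem of \cite{Pin92} and of \cite{BuW}, the boundary Shimura datum being the tautological one on $\mathrm{Res}_{F/\BQ}\mathbb G_m\subset M$. For (3), the $\CO$-cohomology of a finitely generated nilpotent group is that of its pro-$\ell$ completion. Hence the lattice at $g$ depends only on $g_\ell$.
\end{proof}

To the eigensystem $\mu$ of such a summand we attach
\[
\rho_\mu=\xi^*\ab^{-n/2}\oplus\rho_{\tau'}\oplus\xi\ab^{-n/2}.
\]
Put $I(s)=\Ind(\chi\ab^s\otimes\tau)$ and $I=I(\frac12)$. Since $\tau$ is tempered, each local component of $I$ has a unique irreducible quotient. Let $J$ be the product of these quotients. By (a), the infinitesimal character of $I_\infty$ is regular and integral. From now on, $V$ is the representation whose dual has this infinitesimal character. A prime, as in $I'$, denotes the objects attached to $(\chi^{-1},\tau^\vee)$ and $V^\vee$. They have the same $L$-function.

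Let $\lambda$ be the eigensystem of $I$. Its Galois representation is
\[
\rho=\rho^+\oplus\rho_\tau\oplus\rho^-,\qquad\rho^\pm=\chi\ab^{-(n\pm1)/2},
\]
with summands of weights $n+1$, $n$ and $n-1$. By Proposition~\ref{boundary}, the group $G_F$ acts on $\partial H^n[\lambda]$ by $\rho^+$ and on $\partial H^{n-1}[\lambda]$ by $\rho^-$.

\subsection{Partial supports}
Divide the cusps into two Galois-stable sets $\Theta$ and $\Sigma$. Let $j:S_K\hookrightarrow S_K^*\setminus\Theta$ and put
\[
B:=H^n(S_K^*\setminus\Theta,j_!V).
\]
There are exact sequences
\begin{gather}
H^n_c(S_K,V)\to B\xrightarrow{\res}\partial H^n_\Theta(V)\to H^{n+1}_c(S_K,V),\label{seq1}\\
H^{n-1}(S_K,V)\to\partial H^{n-1}_\Sigma(V)\xrightarrow{\ \delta\ }B\to H^n(S_K,V).\label{seq2}
\end{gather}
Define $B'$ with $V^\vee$, and with $\Theta$ and $\Sigma$ exchanged. Poincar\'e duality pairs $B$ with $B'$, and $\langle\delta x,g'\rangle=\pm\langle x,\res g'\rangle$. These sequences and pairings also exist over $\CO$.

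\begin{defi}
Classes $\Psi\in I_f$ and $\Psi'\in I'_f$ are \emph{separated} at a split prime $p_1$ if $\Psi$ is supported above an open and closed subset of $P(\BQ_{p_1})\backslash G(\BQ_{p_1})$, and $\Psi'$ above its complement.
\end{defi}

For $K$ small, these two subsets define $\Theta$ and $\Sigma$. We only use partitions of this kind. The Hecke operators away from $p_1$ then act on $B$ and $B'$.

\section{Eisenstein cohomology}\label{eis}
From now on $L(s,\Pi)$ has a simple zero at $s=\frac12$. In this section we lift the classes of $I_f$ by Eisenstein series, keeping track of Hodge types.

\subsection{The archimedean component}
For a $(\mathfrak g,K_\infty)$-module $\pi$, put $C^\bullet(\pi)=\Hom_{K_\infty}(\wedge^\bullet\mathfrak p,\pi\otimes V)$. This complex is bigraded by total Hodge type, and $d=D'+D''$ accordingly. If $\pi$ is unitary with the infinitesimal character of $V^\vee$, then $d=0$ \cite[II.3]{BW}.

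We use the known structure of the principal series of $\mathrm U(n,1)$; see \cite[VI.4]{BW} and the translation principle. The kernel of $I_\infty\to J_\infty$ is a sum of two discrete series, each with one-dimensional cohomology in degree $n$. The module $J_\infty$ is unitary, with one-dimensional cohomology in degrees $n\pm1$ and none elsewhere. Hence $C^{n-1}(I_\infty)=C^{n-1}(J_\infty)$ is a line, of some type $(a,b)$ with $a+b=n-1$. Moreover $C^n(I_\infty)$ is a plane of closed cochains.

Through the embedding $J_\infty\subset I(-\frac12)_\infty$, the line gives a space of closed $U(\BR)$-invariant $V$-valued forms $\beta$ on $\mathcal D$, of type $(a,b)$. By Kostant's theorem, their $M(\BR)$-type occurs only once in $\wedge^\bullet(\mathrm{Lie}\,U)^*\otimes V$. So they are Kostant's harmonic cochains. Since their exponent is negative, they involve only the differentials $du$ and $d\bar u$.

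The corresponding cochain of $I_\infty$ gives the forms $y\beta$. The forms
\[
D'(y\beta)=\partial y\wedge\beta,\qquad D''(y\beta)=\bar\partial y\wedge\beta
\]
are non-zero and of different types. They therefore span $C^n(I_\infty)$. Their sum spans the coboundaries, so either one spans the cohomology in degree $n$.

For $f\in I_f$, let $\varphi(f)$ be the resulting form on $\mathcal D\times G(\BA_f)$. We identify $I_f$ with a summand of $\partial H^n(V)$ by
\[
f\mapsto\Psi_f:=[D'\varphi(f)].
\]
For $f\in I(-\frac12)_f$ we likewise have a closed form $\varphi^-(f)$, which defines a class in $\partial H^{n-1}(V)$. Choosing the $\beta$ with algebraic coefficients makes both identifications rational over $\Qb$.

\begin{lemma}\label{cinf}
Let $w_0$ exchange $e_+$ and $e_-$. Then $\int_{U(\BR)}(w_0x)^*(y\beta)\,dx=c_\infty\beta$, where $dx$ is Lebesgue measure and $c_\infty\in\pi^{m+1}\Qb^\times$.
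\end{lemma}
\begin{proof}
The integral is the standard intertwining operator. It converges absolutely and has image $J_\infty$, so $c_\infty\neq0$. The element $w_0$ acts by $(z,u)\mapsto(1/z,u/z)$, and $y\mapsto y/|z|^2$. Hence $c_\infty$ is the integral over $\{y=1\}$ of a polynomial in $u,\bar u,z^{\pm1},\bar z^{\pm1}$ with algebraic coefficients.

Put $\varrho=|u|^2$, so that $\mathrm{Re}\,z=-(1+\varrho)/2$. Integration over $\mathrm{Im}\,z$ by residues gives a factor $\pi$. Integration over the spheres $|u|^2=\varrho$ gives a factor $\pi^m$. What remains is a convergent integral over $\varrho>0$ of a Laurent polynomial in $1+\varrho$ with algebraic coefficients, and this is algebraic.
\end{proof}

\subsection{The Eisenstein operator and its constant term}
Let $f=\otimes f_p$ be the standard spherical vector outside a large finite set $R$. The global intertwining operator $M(s)$ acts on it by the local operators $M_p(s)$ at $R$ and at infinity, multiplied by
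\[
c^R(s)=\frac{L^R(s,\Pi)\,\zeta^R(2s)}{L^R(s+1,\Pi)\,\zeta^R(2s+1)}.
\]
The local operators converge for $\mathrm{Re}\,s>0$, because $\tau$ is tempered. The zero of $L^R(s,\Pi)$ cancels the pole of $\zeta^R(2s)$. Thus $M(s)$ is holomorphic at $\frac12$, and so are all Eisenstein series attached to $I(s)$ \cite[IV.1]{MW}. Moreover,
\begin{equation}\label{cvalue}
c^R(\tfrac12)\in\Qb^\times\cdot\pi^{-2}\,L'(\tfrac12,\Pi)/L(\tfrac32,\Pi).
\end{equation}
Let $\mathcal E(f)$ be the value at $s=\frac12$ of the Eisenstein series of $\varphi(f)$. Its constant term is $\varphi(f)+\varphi^-(f^-)$, where $f^-$ is spherical outside $R$ and
\begin{equation}\label{fminus}
f^-_R=c_\infty\,c^R(\tfrac12)\bigotimes_{p\in R}M_p(\tfrac12)f_p.
\end{equation}

\begin{prop}\label{lifts}
Suppose that $f$ is supported on $\Theta$. Then $D'\mathcal E(f)$ and $-D''\mathcal E(f)$ define classes $g_+\in F^{a+1}B_\BC[\lambda]$ and $g_-\in\bar F^{b+1}B_\BC[\lambda]$. Both have residue $\Psi_f$, and
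\[
g_+-g_-=\pm\,\delta\big([\varphi^-(f^-)]|_\Sigma\big).
\]
\end{prop}
\begin{proof}
The space $B_\BC$ and its Hodge filtration are computed by forms of moderate growth at $\Theta$ and rapid decay at $\Sigma$, filtered by total type. This is the resolution of the canonical and subcanonical extensions in \cite[\S2]{Ha90}, which is local on the toroidal compactification; see also \cite{HZ}.

The Eisenstein operator is a map of $(\mathfrak g,K_\infty)$-modules, so it commutes with $D'$ and $D''$. Our two forms are therefore closed. Both operators kill $\varphi^-(f^-)$, so the constant terms are $D'\varphi(f)$ and $-D''\varphi(f)$. These vanish at $\Sigma$ and represent $\Psi_f$ at $\Theta$.

Let $\eta$ be a cut-off function equal to $1$ near $\Sigma$. Then $\mathcal E(f)-\eta\varphi^-(f^-)$ decays rapidly at $\Sigma$. Hence $g_+-g_-=[d\mathcal E(f)]=[d(\eta\varphi^-(f^-))]$, which is the claim.
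\end{proof}

\section{Biextensions and their local heights}\label{biext}
We define the local heights of two separated classes $\Psi$ and $\Psi'$, and compute the one at infinity. We then relate them to algebraic cycles. By Proposition~\ref{lifts}, we can choose $g'\in B'$ with residue $\Psi'$, in the generalized eigenspace dual to $\lambda$.

\subsection{Local heights}
The lifts $g_\pm$ are characterized by the filtration conditions of Proposition~\ref{lifts} and by having the same image in $H^n(S_K,V)$. Indeed $F^{a+1}\cap\bar F^{b+1}=0$ in $H^n_!$, and $\partial H^{n-1}[\lambda]$ has type $(a,b)$. We put
\[
h_\infty(\Psi,\Psi'):=2\pi i\,\langle g_+-g_-,g'\rangle.
\]

Let $v\nmid\ell$ be finite, let $w$ be as in (b), and put $\alpha=\rho^+(w)$. Then $\rho^-(w)=\alpha\nv^{-1}$. By (b) and \eqref{string},
\begin{equation}\label{simple}
\text{none of }\alpha,\ \alpha\nv,\ \alpha\nv^{-1}\text{ is an eigenvalue of }\rho_\tau(w).
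\end{equation}
By Lemma~\ref{ES}, none is an eigenvalue on $H^n_![\lambda]$. So $\Psi$ has a unique $\ell$-adic lift $g\in B[\lambda]$ with $wg=\alpha g$. The monodromy operator $N$ at $v$ divides eigenvalues of $w$ by $\nv$. Hence $Ng$ lies in the image of $\delta$. We put
\[
h_v(\Psi,\Psi'):=\langle Ng,g'\rangle\in\Qb_\ell.
\]
These numbers do not depend on $g'$, nor on the partition containing the two supports. Up to sign and the factor $\log\nv$, they are the local terms of the height pairing of \cite{Sch94}.

\begin{prop}\label{arch}
Let $\Psi=\Psi_f$ and $\Psi'=\Psi_{f'}$, with $f,f'$ factorizable and standard outside $R$. There is $C\in\Qb^\times$ such that
\[
h_\infty(\Psi,\Psi')=C\,\pi^m\,\frac{L'(\frac12,\Pi)}{L(\frac32,\Pi)}\prod_{p\in R}\langle M_p(\tfrac12)f_p,f'_p\rangle.
\]
\end{prop}
\begin{proof}
By Proposition~\ref{lifts}, $h_\infty=\pm2\pi i\langle[\varphi^-(f^-)],\Psi'\rangle$. Poincar\'e duality on the boundary is a non-zero algebraic multiple of the canonical pairing between $I(-\frac12)_f$ and $I'_f$. Now use \eqref{cvalue}, \eqref{fminus} and Lemma~\ref{cinf}.
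\end{proof}

\subsection{Boundary cycles}
Let $\bar Y\to S_K^*$ be a smooth projective toroidal compactification of $Y$ over $F$ \cite{Pin90,Lan}. We choose it so that its boundary components are smooth toric bundles over abelian varieties. Over $\Qb$, these abelian varieties are isogenous to powers of $E$.

Let $X$ be a power of a CM elliptic curve over a finite extension of $F$, viewed over $F$. Choose it so that its cohomology contains a vector $\nu\neq0$ whose character is a Tate twist of $(\rho^+)^{-1}$. Let $\nu'$ be a dual eigenvector. Put $Z=\bar Y\times X$, and write $Z_\Theta$ for the part of $Z$ above a set of cusps $\Theta$.

Since $\Psi$ has degree $n$ and weight $n+1$, the product $\Psi\otimes\nu$ is a Galois-invariant Hodge class in $\partial H^{2j-1}(Y\times X)(j)$ for some $j$.

\begin{defi}\label{cycle}
Let $\Theta_0$ be the support of $\Psi$. A \emph{boundary cycle} for $\Psi$ is a cycle on $Z_{\Theta_0}$, defined over $F$ and with coefficients in $\Qb$, whose class in $H^{2j}_{Z_{\Theta_0}}(Z)(j)$ is the coboundary of $\Psi\otimes\nu$. Boundary cycles for $\Psi'$ are defined with $\nu'$.
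\end{defi}

\begin{lemma}\label{exist}
If $\Psi$ has algebraic coefficients, boundary cycles exist. They are homologically trivial on $Z$.
\end{lemma}
\begin{proof}
The lowest weight part of $H^{2j}_{Z_{\Theta_0}}(Z)$ is a quotient of the cohomology of the components of $Z_{\Theta_0}$. So our class comes from Hodge classes on these components. These are algebraic, because the Hodge conjecture holds for powers of $E$, and hence for toric bundles over them. Averaging over Galois conjugates gives a cycle over $F$. It is homologically trivial because $\Psi$ lifts to $B$.
\end{proof}

\begin{prop}\label{product}
Let $\Psi,\Psi'$ have algebraic coefficients. Suppose that a boundary cycle $z$ for $\Psi$ is zero in $\CH(Z)\otimes\Qb$. Then there is $u\in F^\times\otimes\Qb$ with
\[
h_\infty(\Psi,\Psi')=\pm\log|u|^2,\qquad h_v(\Psi,\Psi')=\pm\ord_v(u)
\]
for all $\ell$ and all $v\nmid\ell$. Here $\log|\cdot|^2$ and $\ord_v$ are extended $\Qb$-linearly.
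\end{prop}
\begin{proof}
By the localization sequence, $z$ is the boundary of a motivic class $\kappa\in H^{2j-1}_{\mathcal M}(Z\setminus Z_{\Theta_0},\Qb(j))$. A boundary cycle $z'$ for $\Psi'$ has dimension $j-1$. Evaluating $\kappa$ on $z'$ gives
\[
u\in H^1_{\mathcal M}(F,\Qb(1))=F^\times\otimes\Qb.
\]

The realization of $\kappa$ vanishes on the proper variety $Z_\Sigma$ for weight reasons. So it lifts to a class $x$ in $\mathcal B:=H^{2j-1}(Z\setminus Z_\Theta,Z_\Sigma)(j)$. The dual of $\mathcal B$ contains $x'=g'\otimes\nu'$, whose coboundary is the class of $z'$. Thus pairing with $x'$ induces evaluation on $z'$ on the group $H^{2j-2}(Z_\Sigma)(j)$. Regulators commute with this evaluation. Therefore $\gamma\mapsto\langle(\gamma-1)x,x'\rangle$ is a Kummer cocycle of $u^{\pm1}$. Likewise, if $x_+\in F^0$ and $x_-\in\bar F^0$ are complex lifts, then $2\pi i\langle x_+-x_-,x'\rangle=\pm\log|u|^2$.

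The group $\mathcal B$ is the cohomology of $Y\times X$ with compact support towards $\Sigma$. So $B[\lambda]\otimes\nu$ is a direct summand, and pairing with $x'$ factors through it. The residue of $x$ differs from $\Psi\otimes\nu$ by a Hodge class coming from $H^{2j-1}(Z_\Theta)(j)$. That group has negative weights, so the two are equal. Hence $x_\pm$ project to $g_\pm\otimes\nu$, by the characterization of $g_\pm$. If we take the $\ell$-adic lift $x$ in the generalized $1$-eigenspace of $w$, it projects to $g\otimes\nu$. The proposition follows.
\end{proof}

\section{Cohomology outside the middle degree}\label{vanish}
We prove two vanishing results. The first is in characteristic zero and uses that the zero of the $L$-function is simple. The second is modulo $\ell$ and is independent of $\Pi$.

\subsection{The representation $J$}
\begin{prop}\label{absent}
Let $p_1$ be a split prime. The prime-to-$p_1$ part of $J_f$ does not occur in $\IH^i$ for $i\neq n$.
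\end{prop}
\begin{proof}
Suppose that it does, through a discrete representation $\pi$. By Theorem~\ref{class}(1), $\pi_{p_1}\simeq J_{p_1}$. By hard Lefschetz, $\pi_\infty$ has cohomology in a degree below $n$. By Lemma~\ref{ES}, the only such degree is $n-1$, and the only Galois constituent of $\IH^{n-1}[\lambda]$ is $\rho^-$. The comparison of \'etale and de Rham cohomology shows that $\IH^{n-1}[\lambda]$ has type $(a,b)$. The unitary representations whose cohomology starts in degree $n-1$ have distinct Hodge types there. So $\pi_\infty\simeq J_\infty$ and $\pi\simeq J$.

If $\pi$ were residual, it would come from a pole at $s=\frac12$ of an Eisenstein series induced from $\chi\ab^s\otimes\tau'$, with $\BCh(\tau')=\BCh(\tau)$. Section~\ref{eis}, applied to $\tau'$, shows that there is no such pole. So $\pi$ is cuspidal.

Consider the completed doubling $L$-function $\Lambda(s,\pi\times\chi^{-1})$. Its local factors are the greatest common divisors of the local zeta integrals \cite[Thm.~5.2]{Yam}. Hence it is holomorphic at $s=\frac12$; compare \cite[Thm.~9.1]{Yam}. Indeed, the doubling Eisenstein series is holomorphic on the unitary axis, and its normalizing factor $\prod_{i=1}^{n+1}L(2s-1+i,\omega^i)$ is holomorphic at $s=\frac12$.

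On the other hand, the local factors of a Langlands quotient are those of its inducing data. So
\[
\Lambda(s,\pi\times\chi^{-1})=\Lambda_F(s+\tfrac12)\,\Lambda_F(s-\tfrac12)\,\Lambda(s,\tau\times\chi^{-1}),
\]
where $\Lambda_F$ is the completed zeta function of $F$. The first two factors have poles at $s=\frac12$. The third has only a simple zero, since $\tau$ is tempered. This is a contradiction.
\end{proof}

\subsection{The sign character at Iwahori level}
Let $\ell>n+1$. Let $q\equiv1\pmod\ell$ be a split prime with $K_q=\GL_{n+1}(\BZ_q)$, and let $K_0\subset K$ have Iwahori level at $q$. Modulo $\ell$, the Iwahori-Hecke algebra is the group algebra of $\BZ^{n+1}\rtimes\mathfrak S_{n+1}$.

\begin{prop}\label{sign}
The sign character of $\mathfrak S_{n+1}$ does not occur in $H^i(S_{K_0},\bar V)$ for $i<n$.
\end{prop}
\begin{proof}
Let $\mathcal X$ be the geometric special fibre of the smooth model of $S_K$ at a place above $q$. It carries a one-dimensional $q$-divisible group $\mathcal G$ of height $n+1$. Let $\mathcal X_h$ be the locus where the connected part of $\mathcal G$ has height $h$. It has dimension $n+1-h$.

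The models with parahoric level classify chains of subgroups of $\mathcal G[q]$. They are finite over the smooth model and semistable. The number $k$ of branches through a point is the number of non-\'etale steps in its chain \cite{TY,HPR}. So the stalk of $R^i\Psi\CO$ there is free of rank $\binom{k-1}{i}$. Let $\mathcal F$ be the sign summand of the direct image on $\mathcal X$ of $R\Psi\CO$ at Iwahori level. Its stalks are free over $\CO$.

We compute their ranks at a point of $\mathcal X_h$. The sign character corresponds to the Steinberg representation of $\GL_{n+1}(\BF_q)$. This is the alternating sum of the permutation representations on partial flags. So the Poincar\'e polynomial of the stalk of $\mathcal F$ is
\[
\pm\sum_{\text{chains}}(-1)^{\text{length}}(1+t)^{k-1}.
\]
The sum is over all chains from bottom to top in the poset of subgroups of $\mathcal G[q]$. This poset is the product of $\{0,\dots,h\}$ and the lattice of subspaces of $\BF_q^{n+1-h}$.

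In the incidence algebra of $\{0,\dots,h\}$, let $\zeta_t$ take the value $1$ on trivial intervals and $1+t$ on the others. Let $\zeta$ be the zeta function of the lattice of subspaces. Then $1+t$ times our sum is, up to sign, the value of $(\zeta_t\otimes\zeta)^{-1}$ on the full interval. The value of $\zeta_t^{-1}$ is the coefficient of $x^h$ in
\[
\Big(1+\frac{(1+t)x}{1-x}\Big)^{-1}=\frac{1-x}{1+tx},
\]
namely $\pm t^{h-1}(1+t)$. Hence $\mathcal F|_{\mathcal X_h}$ is concentrated in degree $h-1$.

At Iwahori level, the reduced preimage of $\mathcal X_h$ is the smooth locus where exactly $h$ branches meet, and $R^{h-1}\Psi\CO$ is lisse on it. Therefore $\mathcal P_h:=(\mathcal F\otimes\bar V)[n]|_{\mathcal X_h}$ is perverse.

By \cite{LS}, the sign part of $H^i(S_{K_0},\bar V)$ is $H^i(\mathcal X,\mathcal F\otimes\bar V)$. Filter this complex by the extensions by zero of the $\mathcal P_h[-n]$. For $h\geq2$, the stratum $\mathcal X_h$ is affine with proper closure, and it contributes $H_c^{i-n}(\mathcal X_h,\mathcal P_h)$. The union $\mathcal X_1^*$ of $\mathcal X_1$ with the cusps is also affine; see \cite{Box,GK} for both facts. It contributes $H_c^{i-n}(\mathcal X_1^*,Rj_*\mathcal P_1)$, where $j:\mathcal X_1\hookrightarrow\mathcal X_1^*$. All these groups vanish for $i<n$, by Artin's theorem.
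\end{proof}

\section{The heights at the finite places}\label{finite}
This section proves the following result and deduces the statements of the introduction.

\begin{thm}\label{zero}
There is an infinite set $\mathcal L$ of primes with the following property. Let $\Psi,\Psi'$ be separated at $p_1$, and let $v$ lie above a prime $p\neq p_1$. Then $h_v(\Psi,\Psi')=0$ for all sufficiently large $\ell\in\mathcal L$.
\end{thm}

\subsection{Auxiliary primes}
A bar denotes semisimplified reduction modulo $\ell$.

\begin{lemma}\label{primes}
There is an infinite set $\mathcal L$ such that, for all $\ell\in\mathcal L$, $r\geq1$ and $p\neq\ell$, there are infinitely many places $\mathfrak q$ of $F$, above split primes $q$, with:
\begin{enumerate}
\item $q\equiv1\pmod{\ell^r}$, and $p$ is not an $\ell$-th power modulo $q$;
\item the eigenvalues of $\mathrm{Frob}_{\mathfrak q}$ on $\bar\rho_\tau\oplus\bar\rho^-$ are distinct.
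\end{enumerate}
\end{lemma}
\begin{proof}
For a place $\mathfrak q_0$ of prime norm $q_0$, let $\beta_i$ be the Frobenius eigenvalues on $\rho_\tau\otimes(\rho^-)^{-1}$. They are algebraic, of absolute value $q_0^{1/2}$. We can choose $\mathfrak q_0$ so that no $\beta_i^2/q_0$, and no $\beta_i/\beta_j$ with $i\neq j$, is a root of unity. To see this, work in one fixed realization, where such roots of unity have bounded order. The Hodge-Tate weights are distinct integers. By Sen's theorem, the conditions therefore define a non-empty open subset of the algebraic monodromy group, and Chebotarev's theorem applies.

Each element of $\Gamma=\{\beta_i\}\cup\{\beta_i/\beta_j\}_{i\neq j}$ is then multiplicatively independent of $q_0$. Let $d$ be a large prime. By Kummer theory, there are infinitely many primes $\mathfrak l$ of $\BQ(\Gamma,\mu_d)$ modulo which $q_0$ is a $d$-th power and no element of $\Gamma$ is. Put $k=(N\mathfrak l-1)/d$. Then $\mathrm{Frob}_{\mathfrak q_0}^{k\ell^r}$ fixes $\mu_{\ell^r}$ and satisfies (2), for an embedding inducing $\mathfrak l$.

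For $\ell$ large, the image of $\bar\rho$ has no composition factor of order $\ell$, since it has no non-trivial normal $\ell$-subgroup \cite[Thm.~0.2]{LP}. The same then holds for the commutator subgroup of $\mathrm{Gal}(F(\bar\rho,\mu_{\ell^r})/F)$. Hence $p^{1/\ell}\notin F(\bar\rho,\mu_{\ell^r})$. So we may modify our element so that it moves $p^{1/\ell}$, and apply Chebotarev's theorem again.
\end{proof}

\subsection{An idempotent}
Fix $v\mid p$ and $w$ as in (b). Let $\varpi\in F_v^\times\subset M(\BQ_p)$ correspond to $w$. Shrink $K$ so that $K_p$ is a pro-$p$ group with an Iwahori factorization for the parabolic subgroup contracted by $\varpi$. Let $T_\varpi$ be the Hecke operator of $\varpi$.

By \cite[\S4]{Cas}, we can scale $T_\varpi$ by a power of $p^{1/2}$ so that its non-zero eigenvalues on $\pi_p^{K_p}$ are of the form $\nv^{n/2}\xi(\varpi)$. Here $\xi$ occurs in the normalized Jacquet module of $\pi_p$, and every such $\xi$ contributes once $K_p$ is small. Since $J_p\subset I(-\frac12)_p$, we may assume that $\alpha$ is an eigenvalue of $T_\varpi$ on $J_f^K$.

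By Proposition~\ref{absent}, there is a Hecke operator $T$ of level $K$, away from $p_1$ and defined over $\Qb$, which is the identity on $J_f^K$ and zero on $\IH^i$ for $i\neq n$. Enlarge $R$ so that it contains $p$, $p_1$, the ramified primes, and the primes involved in $K$ and $T$. Take $\ell\in\mathcal L$ outside $R$, so large that:
\begin{itemize}
\item $\ell>n+1$, and $\ell$ divides neither $p'-1$ for $p'\in R$ nor $\nv^i-1$ for $1\leq i\leq n+1$;
\item $T$ is $\ell$-integral, and $H^\bullet(S_K,V_\CO)$ and $H_c^\bullet(S_K,V_\CO)$ are torsion-free;
\item statement \eqref{simple} remains true modulo $\ell$.
\end{itemize}
In particular, $\alpha$ and $\alpha\nv^{-1}$ are simple eigenvalues of $\bar\rho(w)$, and $\alpha\nv$ is not an eigenvalue.

Fix $r$, and take $q\notin R$ as in Lemma~\ref{primes}. Let $\Delta$ be the largest quotient of $\BF_q^\times$ of $\ell$-power order. Let $K_1$ be the kernel of the map $K_0\to\Delta^{n+1}$ given by the diagonal entries at $q$.

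Consider the cohomology groups at the levels $K$, $K_0$ and $K_1$. Let $e_0$ be the idempotent which localizes at $\lambda$ modulo $\ell$, away from $R\cup\{\ell,q\}$, and at $T_\varpi\equiv\alpha$. Put
\[
e:=\lim_{k\to\infty}(e_0Te_0)^{k!}.
\]
This idempotent is integral and acts on \eqref{seq1} and \eqref{seq2}. It commutes with $G_F$ and with the Hecke operators at $q$. Its action on $I_f^K$ does not depend on $q$, and it is non-zero on $J_f^K$. Every eigensystem $\mu$ in its image has $\bar\rho_\mu\simeq\bar\rho$. Let $e'$ be the transpose of $e$.

\begin{lemma}\label{torsion}
We have $eH^i(S_{K_1},\bar V)=0$ for $i<n$, and $eH_c^i(S_{K_1},\bar V)=0$ for $i>n$. The same holds for $e'$ and $V^\vee$, and with coefficients in $\CO$.
\end{lemma}
\begin{proof}
By duality and Nakayama's lemma, it is enough to treat ordinary cohomology modulo $\ell$. We do so for $e$, the case of $e'$ being the same.

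Let $i<n$. Consider $\mathcal H=eH^i(S_{K_0},\bar V)$ as a module over $\BZ^{n+1}\rtimes\mathfrak S_{n+1}$. Its $\mathfrak S_{n+1}$-invariants are $eH^i(S_K,\bar V)$, which is zero by the choice of $T$. Its sign part is zero by Proposition~\ref{sign}.

Take a system of eigenvalues in $\mathcal H$ for the spherical Hecke operators together with the centre of the Iwahori-Hecke algebra. By \cite[Thm.~IV.3.1]{Sch15}, Hochschild-Serre and duality, it lifts to a cohomological cusp form. By Theorem~\ref{class}, the centre therefore acts through the eigenvalues of $\bar\rho(\mathrm{Frob}_{\mathfrak q})$. Exactly two of these coincide, so their stabilizer is $\mathfrak S_2$.

An irreducible subquotient of $\mathcal H$ is thus induced from a character of $\BZ^{n+1}\rtimes\mathfrak S_2$. By Frobenius reciprocity, it contains the trivial or the sign character of $\mathfrak S_{n+1}$. Hence $\mathcal H=0$. Finally, $K_0/K_1$ is an $\ell$-group, so the Hochschild-Serre spectral sequence gives the vanishing at level $K_1$.
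\end{proof}

\subsection{Integrality of the monodromy}
We now work at level $K_1$. Let $e_\alpha$ be the integral idempotent projecting to the part where the eigenvalues of $w$ are congruent to $\alpha$.

\begin{lemma}\label{interior}
Let $\mu$ be an eigensystem in $eB$. At least one of the following holds.
\begin{enumerate}
\item It does not occur in boundary cohomology, and $N=0$ on $e_\alpha eB[\mu]$.
\item No eigenvalue of $w$ on $eH^n_![\mu]$ is congruent to $\alpha$ or to $\alpha\nv^{-1}$.
\end{enumerate}
\end{lemma}
\begin{proof}
We may assume that $eH^n_![\mu]\neq0$. Let $\pi$ be a discrete representation contributing to it, with parameter $\boxplus\Pi_i[d_i]$.

Suppose that some $d_i$ is larger than $1$. Since $q\equiv1\pmod\ell$, this block has repeated eigenvalues at $\mathrm{Frob}_{\mathfrak q}$ modulo $\ell$. By Lemma~\ref{primes}(2), there is only one such block, it has dimension two, and it reduces to $\bar\rho^+\oplus\bar\rho^-$. So the weight $n$ summand of $\rho_\mu$ reduces to $\bar\rho_\tau$, and Lemma~\ref{ES} gives (2).

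Suppose that all $d_i$ equal $1$. Then $\rho_\mu$ is pure, so $\mu$ does not occur in the boundary, and $B[\mu]=H^n_![\mu]$. The operator $T_\varpi$ has an eigenvalue $\tilde\alpha=\nv^{n/2}\xi(\varpi)\equiv\alpha$ on $\pi_p$. As $\pi_p$ is tempered, Casselman's criterion gives $|\tilde\alpha|\leq\nv^{n/2}$. By Theorem~\ref{class}(3), $\tilde\alpha$ is an eigenvalue of $\rho_\mu(w)$. It is the only one congruent to $\alpha$.

If $N$ were non-zero on $e_\alpha eB[\mu]$, then $\tilde\alpha\nv^{-1}$ would be an eigenvalue of $\rho_\mu(w)$, by Lemma~\ref{ES}. Its absolute value is at most $\nv^{n/2-1}$. By \eqref{string}, its string would also contain $\tilde\alpha\nv$. This is impossible modulo $\ell$.
\end{proof}

\begin{prop}\label{integral}
There is a linear map
\[
\mathcal N:e_\alpha e\,\partial H^n_\Theta(V)\to e\,\partial H^{n-1}_\Sigma(V)
\]
such that $Ng=\delta\mathcal N(\res g)$ for all $g\in e_\alpha eB$. If $\Phi$ in its source and $\Phi'\in\partial H^n_\Sigma(V^\vee)$ are integral, then $\langle\mathcal N\Phi,\Phi'\rangle\in\CO$.
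\end{prop}
\begin{proof}
By Lemma~\ref{torsion}, $\res$ is surjective and $\delta$ is injective on the $e$-parts. We decompose by eigensystems, and only need to consider case (2) of Lemma~\ref{interior}. Note that $N=0$ on boundary cohomology, by Proposition~\ref{boundary}(2).

Let $g\in e_\alpha eB[\mu]$. The image of $Ng$ in $H^n(S_{K_1},V)$ is interior, with eigenvalues congruent to $\alpha\nv^{-1}$. So it is zero, and $Ng$ is in the image of $\delta$. If $\res g=0$, the same argument puts $g$ in the image of $\delta$, so that $Ng=0$. This defines $\mathcal N$.

Let $t$ generate a pro-$\ell$ Sylow subgroup of inertia at $v$. Its eigenvalues in each $\rho_\mu$ are roots of unity of $\ell$-power order, permuted by the $\nv$-th power map. By the choice of $\ell$, they equal $1$. So $t$ is unipotent on $eB$, and we may normalize $N=\log t$. As $N^2g=0$, we have $Ng=(t-1)g$.

By Lemma~\ref{torsion} and \eqref{seq1}, the classes $\Phi$ and $e'\Phi'$ have \emph{integral} lifts $g\in e_\alpha eB$ and $g'\in e'B'$. Then
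\[
\langle\mathcal N\Phi,\Phi'\rangle=\pm\langle(t-1)g,g'\rangle\in\CO.\qedhere
\]
\end{proof}

\subsection{The action of $\Delta$ on the cusps}
\begin{lemma}\label{free}
Left translation by $\BZ_q^\times$ induces a free action of $\Delta$ on the cusps of level $K_1$. It acts on boundary cohomology, and $\mathcal N\circ x=\mathcal N$ for all $x\in\Delta$.
\end{lemma}
\begin{proof}
The cusps are the double cosets in $P(\BQ)U(\BA_f)\backslash G(\BA_f)/K_1$. We can choose representatives $g$ with $g_q$ in $P(\BQ_q)$ times the normalizer of the diagonal torus. This shows that the action factors through $\Delta$.

Suppose that $x$ fixes the cusp of $g$. Then $x=\gamma x_1$, with $\gamma\in M(\BQ)$ and $x_1$ in the image of $P(\BA_f)\cap gK_1g^{-1}$ in $M(\BA_f)$. The element $\gamma$ lies in the image of $P(\BA_f)\cap gKg^{-1}$. Arithmetic subgroups of $M$ are finite, so $\gamma=1$ by neatness. Thus $x$ acts on $e_+$ by a diagonal entry of an element of $K_1$, and is trivial in $\Delta$.

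Now take a summand $\Ind(\xi\otimes\tau')_f$ on which $\mathcal N$ is non-zero, with eigensystem $\mu$. Its Galois character $\xi^*\ab^{-n/2}$ takes a value $\tilde\alpha\equiv\alpha$ at $w$. Since $\alpha$ is a simple eigenvalue of $\bar\rho(w)$, this character reduces to $\bar\rho^+$. Hence $\xi\ab^{-n/2}$ reduces to $\bar\rho^-$.

As $\mathcal N\neq0$, the number $\tilde\alpha\nv^{-1}$ is an eigenvalue of $w$ on $\partial H^{n-1}[\mu]$, and so of $\rho_\mu(w)$. Only one eigenvalue has this residue, namely the value of $\xi\ab^{-n/2}$. Therefore $\xi^*(\varpi)=\nv\,\xi(\varpi)$, that is,
\[
\xi(N_{F/\BQ}\varpi)=\nv^{-1}.
\]

Write $\xi|_{\BA^\times}$ as a Dirichlet character $\psi$ times a real power of the norm. Then $\psi(N_{F/\BQ}\varpi)=1$. Let $\psi_\ell$ be the factor of $\psi$ of $\ell$-power order. It is unramified outside $q$, because $\ell\notin R$ and $\ell\nmid p'-1$ for $p'\in R$. So it is a character of $\Delta$, and it is trivial on $\nv$. By Lemma~\ref{primes}(1), $\nv$ generates $\Delta$, so $\psi_\ell=1$. Since $\Delta$ acts on our summand through $\psi_\ell$, the lemma follows.
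\end{proof}

\begin{proof}[Proof of Theorem~\ref{zero}]
Let $\Phi\in eI_f^K$ and $\Phi'\in(I'_f)^K$ be integral classes, supported on $\Theta$ and $\Sigma$. Let $\tilde\Phi$ be the pullback of $\Phi$ to level $K_1$. It is $\Delta$-invariant, since $\chi$ is unramified at $q$. By Lemma~\ref{free} and Proposition~\ref{boundary}(3), we can write $\tilde\Phi=\sum_{x\in\Delta}x\Phi_1$ with $\Phi_1$ integral. We may replace $\Phi_1$ by $e_\alpha e\Phi_1$.

The covering $S_{K_1}\to S_{K_0}$ is trivial near each cusp, and $[K:K_0]\equiv(n+1)!$ is prime to $\ell$. So $\Phi'$ is the trace of an integral class $\Phi'_1$. By Lemma~\ref{free} and Proposition~\ref{integral},
\[
\pm h_v(\Phi,\Phi')=\langle\mathcal N\tilde\Phi,\Phi'_1\rangle=|\Delta|\,\langle\mathcal N\Phi_1,\Phi'_1\rangle\in\ell^r\CO.
\]
As $r$ is arbitrary, $h_v(\Phi,\Phi')=0$.

It remains to remove the idempotent. Fix $K$-invariant local vectors at $p_1$ with the given supports. Then $\mathrm{vol}(K)\,h_v$ is independent of the level, and defines an invariant pairing between the prime-to-$p_1$ parts of $I_f$ and $I'_f$. Its left kernel is a subrepresentation. By the above and averaging over $K$, it contains a vector with non-zero image in the prime-to-$p_1$ part of $J_f$. Each local component of $I_f$ has a unique irreducible quotient, so such a vector generates the whole module. Hence the pairing is zero.
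\end{proof}

\subsection{Proofs of the main results}
\begin{proof}[Proof of Theorem~\ref{main}]
Let $R$ contain the ramified primes and two split primes $p_1,p_2$. For $p\in R$, choose a compact open subgroup $U_0\subset U(\BQ_p)$. Take $f_p$ supported on $P(\BQ_p)w_0U_0$, with a constant non-zero algebraic value on $w_0U_0$. Then
\[
(M_p(\tfrac12)f_p)(1)=\mathrm{vol}(U_0)f_p(w_0)\neq0.
\]
So we can take $f'_p$ algebraic, supported in a neighbourhood of $P(\BQ_p)$ disjoint from the support of $f_p$, with $\langle M_p(\frac12)f_p,f'_p\rangle\in\Qb^\times$. Put $\Psi=\Psi_f$ and $\Psi'=\Psi_{f'}$. Proposition~\ref{arch} gives (2).

Outside a finite set of places independent of $\ell$, the module $B$ is unramified at all $v\nmid\ell$, so $h_v=0$ there. At each remaining place, Theorem~\ref{zero} applies with $p_1$ or $p_2$. This gives (1).

Suppose that a boundary cycle for $\Psi$ is zero in $\CH(Z)\otimes\Qb$, and let $u$ be as in Proposition~\ref{product}. By (1), $\ord_v(u)=0$ for every finite $v$. As $\CO_F^\times$ is finite, $u$ is trivial. So $h_\infty(\Psi,\Psi')=0$, which contradicts (2). Together with Lemma~\ref{exist}, this gives (3).
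\end{proof}

\begin{proof}[Proof of Corollary~\ref{hecke}]
Take $m=1$ and $\Pi=\phi\ab^{-3/2}$, for instance with $\tau$ trivial and $\chi=\Pi^{-1}$. The exponent of $\Pi_\infty$ is $\pm(k+\frac32)$, so (a) holds, and (b) is automatic. The restriction of $V$ to $\mathrm{SU}(2,1)$ is the $k$-th symmetric power of the standard representation or its dual, as in \cite{BC}. Theorem~\ref{main} gives $h\in\Qb^\times\pi L'(\phi,-1)/L(\phi,0)$. The point $0$ is critical for $\phi$, and $L(\phi,0)\in\Qb^\times\pi c^+$ by \cite{Bla}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{glm}]
If $m\not\equiv2\pmod4$, there is a definite $H$ which is quasi-split at all finite primes. Otherwise there is one which is quasi-split away from the given non-split place. For any $\chi$ as in the introduction, $\Pi\otimes\chi$ is a simple generic parameter, and its local packets on $H$ are non-empty. By the multiplicity formula \cite{CZ}, it equals $\BCh(\tau)$ for some $\tau$. Now apply Theorem~\ref{main}.
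\end{proof}

\end{document}
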